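\documentclass[11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\epsilon}
\newcommand{\lr}{\longleftrightarrow}
\newcommand{\up}{{\uparrow}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\gd}{gd}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Sharp normalization of connection probabilities\\ in the 2D critical random-cluster model}
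\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every cluster weight $q\in[1,4]$, we find the normalization under which the point-to-point connection probabilities of the critical random-cluster model on $a\Z^2$ converge to conformally covariant limits. For $q<4$ it is a pure power of the mesh $a$. For $q=4$ it is $a^{1/8}|\log a|^{-1/16}$ per point, which proves the logarithmic correction predicted for the four-state Potts model. The main tool is an exact determinant formula, valid for all $q\in(0,4]$, for the law of the number of loops surrounding a vertex of an infinite cylinder.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background and motivation}
The probabilities that given vertices lie in the same clusters are the basic correlation functions of the random-cluster (FK) model. Camia \cite{Cam} proved that they have conformally covariant scaling limits for site percolation on the triangular lattice. Camia and Feng \cite[Theorem~1.1]{CF} did the same for the FK model with $q=2$, with the explicit normalization $a^{1/8}$ per point. Their proof combines the convergence of loops to a conformal loop ensemble (CLE) with Wu's asymptotics for the Ising two-point function \cite{Wu}. They pointed out that, for other values of $q$, convergence to CLE would give a weaker statement, in which the normalization is an unevaluated one-arm probability.

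Convergence to CLE is now available. It is proved for $1\le q<4$ in \cite{O1}, and for $q=4$ by Averous, Duminil-Copin, He, Lammers and Manolescu \cite{ADHLM}. The latter paper deduces conformal covariance of connection probabilities with a normalization known to be $a^{1/8+o(1)}$, the exponent coming from \cite{Chen}. The scaling limit cannot detect a slowly varying factor in the normalization. For $q=4$ such a factor has been predicted since the work of Cardy, Nauenberg and Scalapino \cite{CNS}; see also \cite{SaS}.

The purpose of this article is to supply the analog of Wu's theorem for every $q\in[1,4]$, and so to extend the theorem of Camia and Feng, with an explicit normalization, to this whole range.

The closest earlier work is \cite{O2}, which proves a pure power normalization for the length of an FK interface when $1\le q<4$. It does so by continuing electric correlations analytically to charges that impose arm events, and that method may well give the case $q<4$ of Theorem~\ref{thm:arm} below. Our method is different and also covers $q=4$. To our knowledge, the correct order of the one-arm probability at $q=4$ was not known even up to constants, and the formula in Theorem~\ref{thm:exact} is new. For $q=1$, a different determinant for the same quantity was conjectured by Mitra and Nienhuis \cite{MN}.

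\subsection{Random-cluster model}
On a finite planar graph, the critical random-cluster measure gives a set $\omega$ of open edges a weight proportional to $\sqrt q^{\,|\omega|}q^{k(\omega)}$. Here $k(\omega)$ counts clusters after the identifications made by the boundary condition. The interfaces between open and dual clusters form loops on the medial lattice, and the weight is also proportional to $\sqrt q^{\,\#\mathrm{loops}}$. We write $\PP^a_\Omega$ for the measure with free boundary condition on $\Omega^a\subset a\Z^2$, $\PP^a=\PP^a_\C$ for the full-plane measure, and $B_r(z)$ for a Euclidean disc, with $B_r=B_r(0)$. Throughout,
\[
\sqrt q=2\cos\gamma,\quad \gamma\in[0,\pi/2),\qquad
\alpha=\frac{\pi^2/4-\gamma^2}{2\pi(\pi-\gamma)},\qquad
\rho_q(a)=\begin{cases}a^{\alpha},&q<4,\\ a^{1/8}|\log a|^{-1/16},&q=4.\end{cases}
\]
Thus $\alpha=5/48,\ 1/8,\ 2/15,\ 1/8$ for $q=1,2,3,4$. Constants may depend on $q$, and $f\sim g$ means $f/g\to1$.

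\subsection{Connection probabilities of interior vertices}
Let $\Omega$ be a bounded Jordan domain. We write $\Omega^a\to\Omega$ if, for small $a$, the graph $\Omega^a$ contains all edges in any given compact subset of $\Omega$ and lies in any given neighborhood of $\overline\Omega$. We also allow $\Omega=\C$ and $\Omega^a=a\Z^2$. For a partition $\bQ$ of $\{1,\dots,n\}$, let $G(\bQ;z_1^a,\dots,z_n^a)$ be the event that the open clusters induce exactly this partition on the vertices $z_j^a$.

\begin{theorem}\label{thm:main}
Let $q\in[1,4]$ and $\Omega^a\to\Omega$. Let $z_j^a\to z_j$, where $z_1,\dots,z_n\in\Omega$ are distinct, and let $\bQ$ have no singletons.
\begin{enumerate}
\item[(1)] The limit
\[
P(\Omega;\bQ;z_1,\dots,z_n):=\lim_{a\to0}\rho_q(a)^{-n}\,\PP^a_\Omega[G(\bQ;z_1^a,\dots,z_n^a)]
\]
exists in $(0,\infty)$.
\item[(2)] If $\varphi$ maps $\Omega$ conformally onto a bounded Jordan domain $\Omega'$, or if $\Omega=\Omega'=\C$ and $\varphi$ is a M\"obius map that is finite at the $z_j$, then
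\[
P(\Omega';\bQ;\varphi(z_1),\dots,\varphi(z_n))=P(\Omega;\bQ;z_1,\dots,z_n)\prod_{j=1}^n|\varphi'(z_j)|^{-\alpha}.
\]
\end{enumerate}
\end{theorem}

In particular, a pure power of $a$ is a valid normalization if and only if $q<4$. The normalization comes from the following result.

\begin{theorem}\label{thm:arm}
For $q\in[1,4]$ there is $C_1\in(0,\infty)$ such that $\PP^a[0\lr\partial B_1]\sim C_1\rho_q(a)$ as $a\to0$.
\end{theorem}

\begin{corollary}
For the critical $q$-state Potts model on $\Z^2$ there is $C_2=C_2(q)\in(0,\infty)$ such that, as $|x|\to\infty$,
\[
\PP[\sigma_0=\sigma_x]-\frac1q\sim
\begin{cases}C_2|x|^{-4/15},&q=3,\\ C_2|x|^{-1/4}(\log|x|)^{-1/8},&q=4.\end{cases}
\]
\end{corollary}
\begin{proof}
By the Edwards--Sokal coupling, the left side is $(1-1/q)\PP^1[0\lr x]$. Apply Theorem~\ref{thm:main} with $n=2$ and $a=1/|x|$. By part (2), the limit does not depend on the direction of $x$.
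\end{proof}

\subsection{Nesting of loops on the cylinder}
Let $L=2N$. Consider the cylinder $\Z^2/\Z(N,N)$, with the measure obtained as the limit of long finite cylinders with free boundary. Let $\cN$ be the number of contractible loops surrounding the origin. Then $\cN=0$ exactly when the cluster of the origin wraps around the cylinder. For $c\in\{\frac12,1\}$ and real $\beta$, put
\[
\chi_c(x)=2\arctan\Big(\cot(c\gamma)\tanh\frac{\gamma x}\pi\Big),\qquad
K_\beta(x)=\frac{\gamma}{\pi^2}\Re\frac{e^{-\ii\beta}}{\sin(\gamma+\ii\gamma x/\pi)},
\]
taking limits when $\gamma=0$. The Bethe equations with twist $\theta$, for real $x_1<\dots<x_N$, are
\begin{equation}\label{eq:bethe}
Z(x_j)=\pi(2j-N-1),\qquad\text{where}\quad Z(x)=L\chi_{1/2}(x)-\sum_{k=1}^N\chi_1(x-x_k)+2\theta .
\end{equation}

\begin{theorem}\label{thm:exact}
Let $q\in(0,4]$, and let $(x_j)$ be the solution of \eqref{eq:bethe} with $\theta=\gamma$ given by Lemma~\ref{lem:roots}. For every real $\beta$,
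\[
\E\Big[\Big(\frac{\cos\beta}{\cos\gamma}\Big)^{\cN}\Big]=
\frac{\det\big[Z'(x_j)\delta_{jk}+2\pi K_\beta(x_j-x_k)\big]_{j,k=1}^N}{\det\big[Z'(x_j)\delta_{jk}+2\pi K_\gamma(x_j-x_k)\big]_{j,k=1}^N}.
\]
\end{theorem}

\begin{theorem}\label{thm:cyl}
Let $q\in(0,4]$ and $\beta\in[0,\pi/2]$. There is $C_3\in(0,\infty)$ such that, as $N\to\infty$,
\[
\E\Big[\Big(\frac{\cos\beta}{\cos\gamma}\Big)^{\cN}\Big]\sim
\begin{cases}C_3N^{-\frac{\beta^2-\gamma^2}{2\pi(\pi-\gamma)}},&q<4,\\[2pt]
C_3N^{-\frac{\beta^2}{2\pi^2}}(\log N)^{-\frac{\beta^2}{4\pi^2}},&q=4.\end{cases}
\]
In particular, taking $\beta=\pi/2$, we have $\PP[\cN=0]\sim C_3\rho_q(1/N)$.
\end{theorem}

These two theorems do not use convergence to CLE. Together with crossing estimates, they already give Theorem~\ref{thm:arm} up to constants. The preprints \cite{O1,ADHLM} are needed for the existence of $C_1$ and for Theorem~\ref{thm:main}.

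\subsection{Organization of the rest of the paper and outlook}
Section~\ref{sec:pre} states the results that we take from the literature. Section~\ref{sec:cyl} proves Theorems~\ref{thm:exact} and~\ref{thm:cyl}. Section~\ref{sec:con} proves Theorems~\ref{thm:arm} and~\ref{thm:main}, assuming that one macroscopic probability on the cylinder converges. That convergence is proved in Section~\ref{sec:glue}.

We do not compute the constants $C_i$. Unlike \cite{CF}, we treat neither boundary vertices nor general simply connected domains. It would be interesting to find an analog of Theorem~\ref{thm:exact} on a strip, which should give the normalization at boundary vertices.

\section{Preliminaries}\label{sec:pre}
\subsection{Crossing estimates}
Let $q\in[1,4]$. We use duality, the FKG inequality, the domain Markov property and the comparison of boundary conditions without comment. Monotone couplings are built by revealing edges one at a time in an adaptive order, as in \cite{DM}.

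By \emph{RSW} we mean the following result of \cite{DST}. A rectangle of given shape has an open crossing with probability bounded below, whatever the boundary condition at a distance comparable to its size, and the same holds for dual crossings. By comparison, we may also ask an open path to end on a wired boundary, or a dual path to end on a free one, however rough that boundary is. A standard consequence is \emph{mixing}: the laws induced by any two boundary conditions on a set at macroscopic distance from the boundary have a bounded ratio.

For $q<4$, the stronger result \cite[Theorem~1.2]{DMT} holds: every quad of bounded extremal length is crossed with probability bounded below, for every boundary condition.

\begin{lemma}\label{lem:quad}
Let $q<4$. Identify a simply connected lattice domain with the unit disc by a conformal map. Let $I$ be a boundary arc, and let $I'$ be a disjoint boundary arc or an interior disc. Compare the event $I\lr I'$ with the same event in the disc of radius $1-\eps$, with the arcs moved radially. The probability that they differ tends to zero as $a\to0$ and then $\eps\to0$, uniformly in the boundary condition.
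\end{lemma}
\begin{proof}
This is the argument of \cite[Lemma~5.1]{SS}. Move one side at a time. If the two events differ, then an open connecting path, or a dual separating path, reaches the moved side but cannot be continued to the true one. Condition on the extremal such path. Around an endpoint there are of order $\log(1/\eps)$ disjoint half-annuli. By \cite[Theorem~1.2]{DMT}, each provides the continuation with conditional probability bounded below. The same bound shows that a path is unlikely to end near a corner.
\end{proof}

\subsection{Conformal invariance of loop ensembles}
Put $\kappa=4\pi/(\pi-\gamma)$. We use nested CLE, which is conformally invariant. Given one of its loops, each component of the interior of that loop contains an independent CLE.

\begin{theorem}[\cite{O1,ADHLM}]\label{thm:CLE}
For $q\in[1,4)$, the loops of $\PP^a$ converge in law to whole-plane $\CLE_\kappa$, for uniform matching of the macroscopic loops. For $q=4$, the loops of the free measure in simply connected domains that converge in the Carath\'eodory sense converge to $\CLE_4$ in the limiting domain.
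\end{theorem}

For $q=4$, whole-plane convergence follows by taking large domains. Whole-plane CLE is M\"obius invariant \cite{KW,GMQ}. The loops of $\CLE_4$ avoid the boundary, so for $q=4$ the open clusters that meet a given compact set stay, with high probability, in a larger compact set.

The type of a loop records which of its sides is open. Types alternate with nesting, so they are fixed by one global choice, which in the plane is a fair coin by self-duality. A \emph{connection event} states that two sets are joined by an open, or a dual, path inside a third set, all three being piecewise smooth. It is a standard consequence of RSW that such events in the bulk are insensitive to small perturbations of the sets and converge jointly with the typed loops; see \cite{SS,GPS,DKKMO}. We write $\CLE_\Omega$ for the limiting law with free boundary condition.

\begin{lemma}\label{lem:jordan}
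If $\Omega^a\to\Omega$, then $\PP^a_\Omega[A]\to\CLE_\Omega[A]$ for every increasing function $A$ of finitely many open connection events between compact subsets of $\Omega$. The paths may be unrestricted or confined to a compact set.
\end{lemma}
\begin{proof}
Let $\Omega^-\Subset\Omega^+$ be Jordan domains. With probability bounded below, $\Omega^+\setminus\Omega^-$ contains a loop of $\PP^a$ that surrounds $\Omega^-$ and is dual on its inner side. Condition on the outermost one, and let $D$ be the limiting inner component containing $\Omega^-$. By comparison of domains,
\[
\limsup_{a\to0}\PP^a_{\Omega^-}[A]\le\E\big[\CLE_D[A]\big]\le\liminf_{a\to0}\PP^a_{\Omega^+}[A].
\]
Apply this to a pair of domains just inside $\Omega$ and to a pair just outside. As the pairs tend to $\Omega$, conformal invariance gives $\CLE_D[A]\to\CLE_\Omega[A]$.
\end{proof}

\subsection{Wiener--Hopf determinants}
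We write $\hat f(k)=\int f(x)e^{\ii kx}dx$. The following is a special case of the continuous Fisher--Hartwig formula for jump discontinuities. When $b=0$ it is the Akhiezer--Kac formula.

\begin{theorem}[\cite{BW,BSW}]\label{thm:WH}
Let $\sigma=1+\hat K$ satisfy $\Re\sigma\ge1$. Suppose that $\sigma$ is $C^2$ on each of the two closed half-lines, and that $\sigma-1$, $\sigma'$ and $\sigma''$ decay exponentially. Put $b=\frac1{2\pi\ii}\log\frac{\sigma(0+)}{\sigma(0-)}$. Then, for some $E\ne0$, convolution by $K$ satisfies
\[
\det(1+K)_{L^2[0,T]}\sim E\,T^{-b^2}\exp\Big(\frac T{2\pi}\int\log\sigma(k)\,dk\Big),\qquad T\to\infty.
\]
\end{theorem}

\section{Nesting of loops on the cylinder}\label{sec:cyl}
\subsection{Bethe roots}
We combine the continuity method of Yang and Yang \cite{YY} with a real-line form of the integral equation of Destri and de Vega \cite{DdV}.

\begin{lemma}\label{lem:roots}
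Let $0\le\theta\le\gamma<\pi/2$, or $(\gamma,\theta)=(\pi/2,0)$. Then \eqref{eq:bethe} has a unique solution such that
\begin{equation}\label{eq:P}
Z'>0\quad\text{on the set }\{|Z|\le\pi(N-1)\}.
\end{equation}
The Jacobian of \eqref{eq:bethe} is invertible there. The solution is continuous in $(\gamma,\theta)$, and analytic for $\gamma>0$.
\end{lemma}
\begin{proof}
Put $m=\pi/\gamma\in[2,\infty]$, $K=\chi_1'/2\pi$, $\gd x=\arctan\sinh x$ and $Z_\sharp(x)=\pi\sum_k\sgn(x-x_k)$. Define $G$ by $(1-\hat G)(1+\hat K)=1$. Then $\gd+K*\gd=\chi_{1/2}$, and
\[
\hat K(k)=\frac{\sinh((m-2)\pi k/2)}{\sinh(m\pi k/2)}\in[0,1],\qquad
\hat G(k)=\frac1{2\cosh(\pi k/2)}\cdot\frac{\sinh((m-2)\pi k/2)}{\sinh((m-1)\pi k/2)}.
\]
So $G$ is the convolution of $\frac1{2\pi}\sech$ with a nonnegative function of mass $2g$, where $g=\frac{m-2}{2(m-1)}\le\frac12$. Hence $\|G\|_1=g$ and $\|G'\|_1\le2g/\pi$. The definition of $Z$ reads $Z+K*Z_\sharp=L\chi_{1/2}+2\theta$, which is equivalent to
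\begin{equation}\label{eq:nlie}
Z=L\gd+2\theta(1-g)+G*(Z-Z_\sharp).
\end{equation}
Note that $0\le2\theta(1-g)\le\pi(1-2g)$, since $\theta\le\pi/m$.

We claim that, for a solution of \eqref{eq:bethe}, condition \eqref{eq:P} is equivalent to $M:=\sup|Z-Z_\sharp|\le\pi$. Assume \eqref{eq:P}. Then $|Z-Z_\sharp|\le\pi$ on $[x_1,x_N]$, while $Z-Z_\sharp>-\pi$ to the right of this interval and $Z-Z_\sharp<\pi$ to the left. The opposite inequalities follow from \eqref{eq:nlie}: if $M>\pi$, it gives $M\le2\theta(1-g)+gM$, so $M\le2\theta<\pi$, a contradiction.

Conversely, assume $M\le\pi$. Then \eqref{eq:nlie} gives
\begin{equation}\label{eq:close}
|Z-L\gd|\le\pi(1-g),\qquad |Z'-L\sech|\le2g.
\end{equation}
Where $|Z|\le\pi(N-1)$, we get $L|\gd|\le\pi N-\pi g$. Therefore $L\sech=L\cos\gd\ge L\sin(\pi g/L)\ge2\sqrt2\,g$, and
\begin{equation}\label{eq:slope}
Z'\ge(1-2^{-1/2})L\sech>0 .
\end{equation}
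This proves the claim. It also bounds the roots, locally uniformly in $\gamma<\pi/2$.

At $(\pi/2,0)$ we have $Z=L\gd$, and a solution exists. Under \eqref{eq:P}, the Jacobian $Z'(x_j)\delta_{jk}+2\pi K(x_j-x_k)$ is positive definite. Since \eqref{eq:P} is an open condition and $M\le\pi$ is a closed one, a solution exists on the whole connected parameter set.

Finally, under \eqref{eq:P}, $Z_\sharp$ is a fixed nondecreasing function of $Z$. For two solutions put $w=Z-\tilde Z$ and $d=Z_\sharp-\tilde Z_\sharp$. Then
\begin{equation}\label{eq:mono}
w\,d\ge0,\qquad w=-K*d.
\end{equation}
So $\langle d,K*d\rangle\le0$, and $\hat K\ge0$ forces $w=0$. The regularity follows from the implicit function theorem.
\end{proof}

\begin{lemma}\label{lem:edge}
Let $\theta=\gamma<\pi/2$, $B=\log(2L)$ and $d_j=\min(j,N+1-j)$. Then $Z'(x_j)\asymp d_j$ and
\[
|x_{j+1}-x_j-2\pi/Z'(x_j)|\le Cd_j^{-2}.
\]
For fixed $j\ge0$, the quantities $x_{N-j}-B$, $x_{1+j}+B$, $Z'(x_{N-j})$ and $Z'(x_{1+j})$ converge as $N\to\infty$.
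\end{lemma}
\begin{proof}
By \eqref{eq:close} and \eqref{eq:slope}, on $[x_1,x_N]$ we have $Z'\asymp L\sech\asymp\pi N-|Z|$. By \eqref{eq:nlie}, also $|Z''|\le CZ'$ there. The first two statements follow.

We treat the right edge; the left one is the same. The functions $Z(B+\cdot)-\pi N$ are locally bounded in $C^2$. Let $Y$ be a subsequential limit, and let $Y_\sharp$ be the limit of the shifted step functions. By \eqref{eq:nlie},
\[
Y=-e^{-x}+2\theta(1-g)+G*(Y-Y_\sharp),\qquad |Y-Y_\sharp|\le\pi.
\]
For two such limits, $w=Y-\tilde Y$ and $d=Y_\sharp-\tilde Y_\sharp$ are bounded and satisfy \eqref{eq:mono}. Take the cutoff $f(x)=\min\{1,(2-\log|x|/\log R)_+\}$. Symmetrizing the inequality $\int f^2wd\ge0$ and using $0\le\hat K\le1$, we obtain
\[
\|K*(fd)\|_2^2\le\langle fd,K*(fd)\rangle\le\tfrac12\|d\|_\infty^2\iint K(x-y)(f(x)-f(y))^2\,dx\,dy.
\]
Since $K(x)\le C/(1+x^2)$, the right side is $O(1/\log R)$. Letting $R\to\infty$ gives $w=0$. So the limit is unique, and by \eqref{eq:slope} the roots and slopes converge.
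\end{proof}

\subsection{Proof of Theorem~\ref{thm:exact}}
The argument uses classical tools of the algebraic Bethe ansatz \cite{KBI}, the $F$-basis of \cite{MS}, and a reduction of an Izergin-type determinant in the spirit of \cite{KM}. The new step is Lemma~\ref{lem:pair}, which allows an arbitrary weight for the loops surrounding the origin. We assume $\gamma>0$; the case $\gamma=0$ then follows by continuity.

\subsubsection{Link patterns and spins}
Let $W_L$ be the space spanned by the non-crossing pairings of $L$ points on the boundary of a punctured disc. Gap $i$ lies between points $i$ and $i+1$, and gap $0$ is gap $L$. A \emph{cup} is an arc that is homotopic to a gap. For $1\le i<L$, let $\cup_i:W_{L-2}\to W_L$ insert a cup at gap $i$, and let $\cap_i:W_L\to W_{L-2}$ join the points $i$ and $i+1$. A closed loop is replaced by the factor $2\cos\theta$ if it surrounds the puncture, and by $2\cos\gamma$ otherwise. Put $e_i=\cup_i\cap_i$. Let $\cup_0$ insert a cup at gap $0$, and let $\mathsf r$ be the rotation $i\mapsto i+1$.

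Exactly one pattern has its only cup at gap $k$. Let $s_k$ be the coefficient of this pattern. Then
\begin{equation}\label{eq:s}
s_k\cup_i=\delta_{ik}s_{k-1}\quad(1\le i<L),\qquad s_{k+1}\mathsf r=s_k,\qquad s_L=s_0.
\end{equation}
Gluing two patterns $v,w$ produces loops on a cylinder. Let $\cB_\beta(v,w)$ be the product of their weights, where now a contractible loop surrounding gap $0$ has weight $2\cos\beta$.

Put $\fq=e^{\ii\gamma}$ and $t=e^{\ii\beta}$. On $V_L=(\C^2)^{\otimes L}$, let $\cup_i$ insert $|\dn\up\rangle+\fq|\up\dn\rangle$, and let $\cap_i$ contract with $\fq^{-1}\langle\dn\up|+\langle\up\dn|$. These maps satisfy the planar cup and cap relations with loop weight $2\cos\gamma$. Let $\Pi_k$ be the projection on states with $k$ down spins.

\begin{lemma}\label{lem:pair}
There are linear maps $\Lambda:W_L\to V_L$ and $\Lambda':W_L\to V_L^*$ such that $\Lambda$ commutes with all $\cup_i$ and $\cap_i$ for $1\le i<L$, $\Lambda'(\cup_iv)=\Lambda'(v)\cap_i$, $\Lambda'(\cap_iv)=\Lambda'(v)\cup_i$, and
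\[
\langle\dn^k\up^{L-k}|\Lambda w=s_k(w),\qquad \Lambda'(v)|\up^k\dn^{L-k}\rangle=s_k(v).
\]
Moreover,
\begin{equation}\label{eq:pair}
\cB_\beta(v,w)=\sum_{k=0}^Lt^{k-N}\,\Lambda'(v)\,\Pi_k\,\Lambda w .
\end{equation}
\end{lemma}
\begin{proof}
The covectors $\langle\dn^k\up^l|c$, where $c$ is a planar diagram of caps, form a basis of $V_L^*$. Indeed, they are triangular in the spin basis, as one sees by matching $\up$ with $\dn$ like parentheses. Define $\Lambda$ by $\langle\dn^k\up^l|c\Lambda=s_kc$. It commutes with caps by construction. It commutes with cups because $\langle\dn^k\up^l|\cup_i=\delta_{ik}\langle\dn^{k-1}\up^{l-1}|$, which matches \eqref{eq:s}. The map $\Lambda'$ is obtained in the same way, after exchanging $\up$ with $\dn$ and $\fq$ with $\fq^{-1}$.

On both sides of \eqref{eq:pair}, a cup at a gap $i\ne0$ in one argument can be traded for a cap in the other. By induction on $L$, it remains to treat the case where $v$ and $w$ both have their only cup at gap $0$. The left side is then $(t+t^{-1})^N$. We claim that
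\begin{equation}\label{eq:cup0}
\Lambda(\cup_0w)=\up\otimes\Lambda w\otimes\up+\dn\otimes\Lambda w\otimes\dn+\up\otimes w'\otimes\dn
\end{equation}
for some $w'$. The same then holds for $\Lambda'$, with last term $\dn\otimes v'\otimes\up$. The last terms do not contribute to the pairing. So inserting $\cup_0$ in both arguments multiplies the right side of \eqref{eq:pair} by $t+t^{-1}$, as required.

To prove \eqref{eq:cup0}, fix the first and last spins. Caps on the middle spins commute with $\cup_0$, so it suffices to test the middle spins against $\langle\dn^k\up^l|$. For end spins $(\dn,\up)$ we get $s_{k+1}(\cup_0w)=0$. So this whole component vanishes. For end spins $(\up,\up)$ and $k=0$ we get $s_0(\cup_0w)=s_0(w)$. For $k\ge1$, use
\[
\langle\up\dn^k\up^{l+1}|=\langle\dn^{k-1}\up^{l+1}|\cap_1-\fq^{-1}\langle\dn\up\dn^{k-1}\up^{l+1}|.
\]
The second term has end spins $(\dn,\up)$ and vanishes. Since $\cap_1\cup_0=\mathsf r^{-1}$, the first gives $s_{k-1}(\mathsf r^{-1}w)=s_k(w)$. The case $(\dn,\dn)$ is symmetric, with a cap on the last two spins.
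\end{proof}

\subsubsection{The leading eigenvector}
Let $\check R_i(u)=1+\frac{\sin u}{\sin(\gamma-u)}e_i$. These operators satisfy the Yang--Baxter equation, and $\check R_i(u)\check R_i(-u)=1$. Given small $\xi_1,\dots,\xi_L$, let $T(u)$ be the periodic row transfer matrix on $W_L$ in which the horizontal line crosses column $j$ by $\sin(\gamma-u+\xi_j)\check R(u-\xi_j)$. The matrices $T(u)$ commute. Put
\[
A(u)=\prod_j\sin(\gamma-u+\xi_j),\qquad D(u)=\prod_j\sin(u-\xi_j),\qquad z=e^{-\ii\theta}.
\]
For $\xi=0$ and $u=\gamma/2$ the two tiles have equal weights, and $T$ is a primitive nonnegative matrix. Its Perron--Frobenius vector continues to an eigenvector $\psi$ for small $\xi$. Let $\psi'$ be the corresponding vector for $-\xi$. When $\theta=\gamma$ and $\xi=0$, placing the origin at gap $0$ gives
\begin{equation}\label{eq:prob}
\E[(\cos\beta/\cos\gamma)^{\cN}]=\cB_\beta(\psi',\psi)/\cB_\gamma(\psi',\psi).
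\end{equation}

\begin{lemma}\label{lem:TQ}
The eigenvalue of $T(u)$ on $\psi$ is $(-1)^N\tau(u)$, where
\begin{equation}\label{eq:TQ}
\tau(u)Q(u)=zA(u)Q(u+\gamma)+z^{-1}D(u)Q(u-\gamma),\qquad Q(u)=\prod_{j=1}^N\sin(u-u_j).
\end{equation}
The $u_j$ are analytic in $\xi$ and equal $\gamma/2+\ii\gamma x_j/\pi$ at $\xi=0$.
\end{lemma}
\begin{proof}
For $\xi=0$ and $u=\gamma/2+\ii\gamma x/\pi$, we have
\begin{equation}\label{eq:aux}
\frac{D(u)Q(u-\gamma)}{z^2A(u)Q(u+\gamma)}=(-1)^Ne^{\ii Z(x)}.
\end{equation}
So \eqref{eq:bethe} says that the right side of \eqref{eq:TQ} vanishes at the $u_j$. By Lemma~\ref{lem:roots}, this solution continues to small $\xi$.

Orienting the loops \cite{BKW} intertwines $T(u)$ with the six-vertex transfer matrix with twist $z$, in the sector with $N$ down spins. Both spaces have dimension $\binom LN$. The intertwiner is generically invertible, because the loop Gram matrix factors through it. Hence the two matrices have the same characteristic polynomial.

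By the algebraic Bethe ansatz \cite{KBI}, $(-1)^N\tau$ is a six-vertex eigenvalue whenever the Bethe vector is nonzero. At $(\gamma,\theta,\xi)=(\pi/2,0,0)$ this vector is the Slater determinant with momenta $\pi(2j-N-1)/L$. Its entries have constant phase, so it is the Perron--Frobenius vector. The lemma therefore holds near this point. Both $\tau$ and the simple leading eigenvalue of the loop matrix are analytic along the segment from $(\pi/2,0)$ to $(\gamma,\theta)$, so it holds in general.
\end{proof}

\begin{lemma}\label{lem:sum}
For small distinct $\xi_j$,
\begin{equation}\label{eq:sum}
\frac{\cB_\beta(\psi',\psi)}{s_0(\psi')s_0(\psi)}=\sum_{h\subset\{1,\dots,L\}}t^{N-|h|}\prod_{i\in h}\frac{z^2Q(\xi_i+\gamma)^2}{Q(\xi_i)^2}\prod_{i\in h,\,j\notin h}\frac{\sin(\gamma-\xi_i+\xi_j)}{\sin(\xi_i-\xi_j)}.
\end{equation}
\end{lemma}
\begin{proof}
For an ordering $\sigma$ of the columns, let $R_\sigma$ be the product of $\check R$-matrices leading to it. Here the exchange of adjacent columns $(i,j)\to(j,i)$ is given by $\check R(\xi_i-\xi_j)$. Put $\psi^\sigma=R_\sigma\psi$, which is an eigenvector of the reordered transfer matrix. Define $\psi'^\sigma$ likewise with $-\xi$. By \eqref{eq:s}, $s_0(\psi^\sigma)=s_0(\psi)\ne0$.

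At $u=\xi_{\sigma_1}$, the transfer matrix is $A(u)$ times the operator that carries the first column across all the others and then applies $\mathsf r$. By Lemma~\ref{lem:TQ},
\[
\mathsf r\,\psi^{(\sigma_2,\dots,\sigma_L,\sigma_1)}=y_{\sigma_1}\psi^\sigma,\qquad y_i=(-1)^Nz\,Q(\xi_i+\gamma)/Q(\xi_i).
\]
The number $\cB_\gamma(\psi',\psi)\ne0$ is invariant under simultaneous reordering and rotation. So $\psi'$ satisfies the same relation with $y_i^{-1}$. Iterating and using \eqref{eq:s},
\begin{equation}\label{eq:sk}
s_k(\psi^\sigma)=(y_{\sigma_1}\cdots y_{\sigma_k})^{-1}s_0(\psi),\qquad s_k(\psi'^\sigma)=y_{\sigma_1}\cdots y_{\sigma_k}\,s_0(\psi').
\end{equation}
Taking $k=L$ gives $\prod_iy_i=1$.

For $|h|=k$, define in the spin space
\[
\langle h|=\langle\dn^k\up^{L-k}|R_{(h,h^c)},\qquad |h\rangle=R_{(h^c,h)}^{-1}|\up^{L-k}\dn^k\rangle .
\]
The order inside each block is irrelevant, since $e_i$ kills equal spins. Passing from $\up^{L-k}\dn^k$ to $\dn^k\up^{L-k}$ takes at least $k(L-k)$ exchanges. The ordering $(h^c,h)$ can be turned into $(h',h'^c)$ with $|h\cap h'|\,|h^c\cap h'^c|$ exchanges. Hence $\langle h'|h\rangle=0$ for $h'\ne h$. For $h'=h$ every exchange must swap two spins, so
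\[
\langle h|h\rangle=\prod_{i\in h,\,j\notin h}\frac{\sin(\xi_j-\xi_i)}{\sin(\gamma-\xi_j+\xi_i)},\qquad \Pi_k=\sum_{|h|=k}\frac{|h\rangle\langle h|}{\langle h|h\rangle}.
\]
By Lemma~\ref{lem:pair}, $\langle h|\Lambda\psi=s_k(\psi^{(h,h^c)})$ and $\Lambda'(\psi')|h\rangle=s_{L-k}(\psi'^{(h^c,h)})$. Insert these formulas and \eqref{eq:sk} into \eqref{eq:pair}, and replace $h$ by $h^c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Write $\propto$ for equality up to a factor independent of $t$, and put $c_t=-z^2/t$. Expand by columns and use Cauchy's determinant. This identifies \eqref{eq:sum} with
\[
t^N\det\Big[\frac1{\sin(\xi_j+\gamma-w_i)}+\frac{c_t}{\sin(\xi_j-w_i)}\Big]\Big/\det\Big[\frac1{\sin(\xi_j+\gamma-w_i)}\Big],
\]
in the limit where $w_1,\dots,w_L$ tend to the roots $u_j$, each taken twice.

Multiply row $i$ of the numerator by $A(w_i)D(w_i)$. Its entries become $(\mathcal LP)(w_i)$ for $P(u)=\prod_{l\ne j}\sin(\xi_l-u)$, where
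\[
(\mathcal LP)(u)=D(u)P(u-\gamma)+c_tA(u)P(u).
\]
These functions $P$ form a basis of the span of products of $L-1$ sines. So $\cB_\beta(\psi',\psi)\propto t^N\Delta$, where $\Delta$ is the determinant of the map sending $P$ to the values of $\mathcal LP$ and $(\mathcal LP)'$ at the $u_j$.

Write $f^\pm(u)=f(u\pm\gamma)$. Since $Q$ and $Q^+$ have no common zero, each $P$ is uniquely of the form $QP_1^++Q^+(P_2-tP_1)$, with $P_1,P_2$ in the span of products of $N-1$ sines. The determinant of this change of variables does not depend on $t$. By \eqref{eq:TQ},
\[
\mathcal LP=c_tAQ^+P_2+QDP_2^-+zQ\big[\tau P_1-t^{-1}zAP_1^+-tz^{-1}DP_1^-\big].
\]
The values at the $u_j$ involve only $P_2$ and contribute $c_t^N$, which cancels the dependence on $t$ of the factor $t^N$. What remains is the determinant of the map sending $P_1$ to the values of the bracket at the $u_j$.

Use the basis $P_1=Q(u)/\sin(u-u_k)$, and divide row $j$ by $z^{-1}D(u_j)Q^-(u_j)=-zA(u_j)Q^+(u_j)$. We obtain
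\[
\cB_\beta(\psi',\psi)\propto\det\Big[\delta_{jk}\Big(\log\frac{DQ^-}{AQ^+}\Big)'(u_j)+\frac{t^{-1}}{\sin(\gamma+u_j-u_k)}+\frac t{\sin(\gamma-u_j+u_k)}\Big].
\]
Divide by the same identity at $\beta=\gamma$, and let $\xi\to0$. By \eqref{eq:aux}, the matrix tends to $\pi/\gamma$ times the one in the theorem. Now apply \eqref{eq:prob}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cyl}}
Let $\nu_N=\sum_j\frac{2\pi}{Z'(x_j)}\delta_{x_j}$. Up to the common factor $\prod_jZ'(x_j)$, the determinants in Theorem~\ref{thm:exact} are $\det(1+K_\beta)_{L^2(\nu_N)}$ and $\det(1+K_\gamma)_{L^2(\nu_N)}$. With $m=\pi/\gamma$, we have
\begin{equation}\label{eq:symbol}
\hat K_\beta(k)=\frac{\cosh((m-2)\pi k/2-\ii\beta)}{\cosh(m\pi k/2)}\quad(\gamma>0),\qquad
\hat K_\beta(k)=e^{-\pi|k|-\ii\beta\sgn k}\quad(\gamma=0).
\end{equation}
For $\beta\in[0,\pi/2]$, this gives $\Re\hat K_\beta\ge0$ and $|\hat K_\beta|\le2e^{-\pi|k|}$.

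\begin{lemma}\label{lem:det}
For $\beta\in[0,\pi/2]$, the ratio $\det(1+K_\beta)_{L^2(\nu_N)}/\det(1+K_\beta)_{L^2[-B,B]}$ has a finite nonzero limit.
\end{lemma}
\begin{proof}
Let $\varsigma$ be the function with Fourier transform $e^{-\pi|k|/2}$, and put $P_x=|\varsigma(\cdot-x)\rangle\langle\varsigma(\cdot-x)|$ on $L^2(\mathbb R)$. The map $x\mapsto P_x$ is Lipschitz in trace norm. Let $J$ be the bounded Fourier multiplier $e^{\pi|k|}\hat K_\beta$, so that $\Re J\ge0$. For a finite positive measure $\nu$, put $M_\nu=\int P_x\,d\nu$. Then $\det(1+K_\beta)_{L^2(\nu)}=\det(1+JM_\nu)$. For any bounded $M\ge0$,
\begin{equation}\label{eq:inv}
(1+JM)^{-1}=1-JM^{1/2}(1+M^{1/2}JM^{1/2})^{-1}M^{1/2}
\end{equation}
exists and has norm at most $1+\|J\|\|M\|$.

By Lemma~\ref{lem:edge}, the operator $\frac{2\pi}{Z'(x_j)}P_{x_j}-\int_{x_j}^{x_{j+1}}P_x\,dx$ has trace norm $O(d_j^{-2})$. Split the sum over $j$ at $N/2$ and add the end terms. This gives
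\[
M_{\nu_N}=M_{[-B,B]}+E_N^++E_N^-,
\]
where $E_N^\pm$, translated by $\mp B$, converges in trace norm to an operator $E^\pm$.

The ratio in the lemma is $\det(1+T_N^++T_N^-)$, with $T_N^\pm=(1+JM_{[-B,B]})^{-1}JE_N^\pm$. After translation by $-B$, the operator $M_{[-B,B]}$ converges strongly to $M_{(-\infty,0]}$. By \eqref{eq:inv}, the translate of $T_N^+$ then converges in trace norm to $T^+=(1+JM_{(-\infty,0]})^{-1}JE^+$. The same holds for $T_N^-$. Translation by $2B$ tends weakly to zero, so $T_N^+T_N^-\to0$ in trace norm. Hence the ratio tends to $\det(1+T^+)\det(1+T^-)$.

Finally, $M_{(-\infty,0]}+E^+\ge0$, being a weak limit of translates of $M_{\nu_N}$. By \eqref{eq:inv}, $1+T^+$ is invertible, and so is $1+T^-$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cyl}]
For $\gamma>0$, the symbol factorizes:
\[
1+\hat K_\beta(k)=\frac{2\cosh\frac{(m-1)\pi k-\ii\beta}2\,\cosh\frac{\pi k+\ii\beta}2}{\cosh(m\pi k/2)}.
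\]
Using $\int\log|\cosh(x+\ii b)/\cosh x|\,dx=-b^2$, we find
\[
\int\log\frac{1+\hat K_\beta}{1+\hat K_\gamma}\,dk=-\frac{\beta^2-\gamma^2}{2(\pi-\gamma)}.
\]
This extends to $\gamma=0$ by continuity. Apply Lemma~\ref{lem:det} and Theorem~\ref{thm:WH}, with $T=2B=2\log N+2\log4$, to both determinants. For $\gamma>0$ the symbols are continuous, and we get the stated power of $N$. For $\gamma=0$ the denominator still has a continuous symbol. The numerator has $\sigma(0\pm)=1+e^{\mp\ii\beta}$, so $b=-\beta/2\pi$. This gives the extra factor $T^{-\beta^2/4\pi^2}$.
\end{proof}

\section{Connection probabilities of interior vertices}\label{sec:con}
From now on $q\in[1,4]$.

\subsection{One-arm event coupling}
Put $\pi^a=\PP^a[0\lr\partial B_1]$ and $\pi^a(\eps,R)=\PP^a[B_\eps\lr\partial B_R]$. Let $\pi(\eps,R)>0$ be the limit of the latter as $a\to0$.

Consider an FK measure $\PP$ on a graph containing $B_r(z)\cap a\Z^2$, where $z$ is a vertex and $r<1$ is fixed. Call an increasing event $F$ \emph{rooted at $z$} if it implies $z\lr\partial B_r(z)$ and has the following property. Whenever an open circuit $\Gamma\subset B_r(z)$ surrounds $z$, the event $F$ holds if and only if $z\lr\Gamma$ and $F$ holds after all edges inside $\Gamma$ are opened. Let $F^\eps$ be the event that $F$ holds after all edges of $B_\eps(z)$ are opened. The next lemma is a ratio form of the couplings in \cite{Kes,GPS,CF}.

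\begin{lemma}\label{lem:ratio}
There is $c>0$ such that, for $F$ rooted at $z$, small $\eps$ and $a\ll\eps$,
\[
\frac{\PP[F]}{\pi^a}=\frac{\PP[F^\eps]}{\pi^a(\eps,1)}\big(1+O(\eps^c)\big).
\]
\end{lemma}
\begin{proof}
By FKG, $\PP[\,\cdot\mid F^\eps]$ dominates the free measure on $B_r(z)$, also after any edges have been revealed. Couple the two monotonically, revealing edges from the outside, until the free sample shows its outermost open circuit $\Gamma$ in $B_r(z)\setminus B_{2\eps}(z)$. This circuit exists with probability $1-O(\eps^c)$, and its law depends on neither $\PP$ nor $F$.

Given $\Gamma$, the law inside is the wired measure conditioned on $B_\eps(z)\lr\Gamma$. Let $f(\Gamma)$ be the probability of $z\lr\Gamma$ under this law. Put $p=\PP^a[0\lr\partial B_\eps]$. Gluing with a circuit in $B_{2\eps}(z)\setminus B_\eps(z)$ gives $f(\Gamma)\ge c'p$. If $\Gamma$ does not exist, then $F$ has conditional probability $O(p)$ by mixing, because $F^\eps$ does not depend on the edges of $B_\eps(z)$. Hence
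\[
\PP[F\mid F^\eps]=\E[f(\Gamma);\ \Gamma\text{ exists}]\,(1+O(\eps^c)).
\]
Compare with the same formula for the event $0\lr\partial B_1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:arm} modulo a key proposition}
Scale the cylinder to circumference $1$, so that $a=1/(N\sqrt2)$. Let $F_{\rm w}=\{\cN=0\}$ be the event that the cluster of the origin wraps around the cylinder. It is rooted at the origin.

\begin{proposition}\label{prop:key}
For fixed small $\eps$, the probability of $F_{\rm w}^\eps$ converges as $N\to\infty$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:arm}]
By RSW, the limit in Proposition~\ref{prop:key} is positive. By Lemma~\ref{lem:ratio}, the upper and lower limits of $\PP[F_{\rm w}]/\pi^a$ lie in $(0,\infty)$, and their ratio is $1+O(\eps^c)$ for every small $\eps$. So this quotient converges. Theorem~\ref{thm:cyl} now gives the result along the meshes $a=1/(N\sqrt2)$. Since $\pi^a$ is monotone in $a$, it holds for all $a\to0$.
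\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\begin{proof}[Proof of part (1)]
Let $F(\bQ)$ be the increasing event that the vertices in each block of $\bQ$ are connected. By inclusion--exclusion, the indicator of $G(\bQ)$ is an integer combination of the indicators of $F(\bQ')$, with $\bQ'$ coarser than $\bQ$. None of these partitions has singletons, so $F(\bQ')$ is rooted at each $z_j^a$.

Let $F$ be one of these events, and let $F^{\boldsymbol\eps}$ be obtained by opening the discs $B_{\eps_j}(z_j)$. Apply Lemma~\ref{lem:ratio} at each point in turn. The probability of $F^{\boldsymbol\eps}$ converges, by Theorem~\ref{thm:CLE} and Lemma~\ref{lem:jordan}. As in the previous proof, we conclude that
\begin{equation}\label{eq:limit}
\lim_{a\to0}\frac{\PP^a_\Omega[F]}{(\pi^a)^n}=\lim_{\boldsymbol\eps\to0}\frac{\CLE_\Omega[F^{\boldsymbol\eps}]}{\prod_j\pi(\eps_j,1)},
\end{equation}
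where both limits exist and are finite. Theorem~\ref{thm:arm} lets us replace $\pi^a$ by $C_1\rho_q(a)$.

For positivity, join the points of each block by a tree in $\Omega$, with the trees disjoint. Ask for open connections near the trees and for a dual circuit around each tree. By RSW, FKG and mixing, this has probability at least $c(\pi^a)^n$.
\end{proof}

\begin{proof}[Proof of part (2)]
Fix $\lambda>0$. Use scale invariance, then Lemma~\ref{lem:ratio} for the event $0\lr\partial B_{1/\lambda}$, and then Theorem~\ref{thm:arm}:
\[
\lim_{\eps\to0}\frac{\pi(\lambda\eps,1)}{\pi(\eps,1)}=\lim_{\eps\to0}\frac{\pi(\eps,1/\lambda)}{\pi(\eps,1)}=\lim_{a\to0}\frac{\pi^{\lambda a}}{\pi^a}=\lambda^\alpha.
\]
The set $\varphi(B_\eps(z_j))$ lies between two discs centered at $\varphi(z_j)$, of radii $(1\pm o(1))|\varphi'(z_j)|\eps$. The event $F^{\boldsymbol\eps}$ is monotone in the discs, and CLE is conformally invariant. So \eqref{eq:limit} gives the covariance rule for each $F$, and hence for $G(\bQ)$.
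\end{proof}

\section{Scaling limit on the cylinder}\label{sec:glue}
Theorem~\ref{thm:CLE} concerns the plane. To prove Proposition~\ref{prop:key}, we cut the cylinder open along explored interfaces, which leaves a planar domain with alternating boundary conditions. We first show that the measure in such a domain converges. We then recover the law of the cut as the fixed point of a contracting Markov kernel. Explorations of this kind appear in \cite{SS,GPS,DM}.

\subsection{Domains with alternating boundary conditions}
Let $D^a$ be simply connected lattice domains converging in the Carath\'eodory sense to a bounded domain $D$. Let finitely many marked boundary points converge to distinct prime ends. They divide the boundary into arcs, each of them free or wired. No two wired arcs are adjacent, and all wired arcs are wired together.

We make one geometric assumption. Each marked point is the apex of a sector contained in $D$. Moreover, every small circle around it, followed from the sector in both directions until it leaves $D^a$, ends on the two adjacent arcs once $a$ is small.

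We identify $D^a$ with the unit disc, using conformal maps that converge locally uniformly, and we measure distances in the disc. The \emph{$(r,\eps)$-collar} of an arc consists of the points within $\eps$ of the arc whose angular distance from its endpoints exceeds $r$. To \emph{freeze} a part of a collar, lying between the arc and a lengthwise path, means to close its edges if the arc is free and to open them if it is wired. Limits are taken in the order $a\to0$, $\eps\to0$, $r\to0$.

\begin{lemma}\label{lem:tip}
Fix $R>0$ and freeze any parts of the collars. Consider two measures obtained by changing the graph and the boundary condition arbitrarily within distance $2r$ of the marked points. They can be coupled to agree at distance more than $R$ from the marked points, with probability tending to one.
\end{lemma}
\begin{proof}
Between distances $2r$ and $R$ from a marked point lie an unbounded number of disjoint Euclidean annuli of fixed shape. We explore them from the inside. It suffices to show that in each annulus, whatever has been revealed before, the two configurations can with probability bounded below be given a common \emph{screen}. By this we mean a revealed crosscut that determines the boundary condition beyond it. If both adjacent arcs are free, we use the innermost dual crosscut of an auxiliary sample that dominates both configurations.

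Suppose that one arc is wired and the other free. In the sector, take a rectangle running across the annulus, and divide it into three lengthwise strips. In the strip on the wired side, look for the open lengthwise crossing closest to the middle strip. In the strip on the free side, look for the closest dual crossing. Call the region between them the band. It is found without revealing anything on its two outer sides.

With probability bounded below, both crossings exist and exactly one interface crosses the band lengthwise. To see this, use RSW to produce the dual crossing, joined to the free side of the rectangle, and an open crossing of the middle strip. Then condition on the open crossing of the rectangle closest to the free side, and connect it across to the wired side. By mixing, the two configurations can be given the same such band with probability bounded below.

Given the band, consider the corridor that follows the annulus from the open side of the band to the wired arc. There both configurations dominate one auxiliary sample, which is wired at the two ends of the corridor and free on its sides. By RSW, this sample joins the two ends with probability bounded below. Reveal its innermost such path. In the same way, find a common dual path from the band to the free arc.

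The two paths and the band form a screen. Indeed, only one open cluster crosses the band, and it is attached to the wired arc.
\end{proof}

Call an arc \emph{stable} if for every $r$ there are simply connected domains $V^a\subset D^a$ with three properties. They contain the $(r,\eps_0)$-collar of the arc, for some fixed $\eps_0>0$. They converge in the Carath\'eodory sense to a domain $V$. Finally, when all of $\partial V^a$ has the boundary condition of the arc, connection events in compact subsets of $V$ converge to their CLE probabilities. Polygonal arcs are stable by Lemma~\ref{lem:jordan} and duality.

\begin{lemma}\label{lem:collar}
Suppose that $q=4$, or that all arcs are stable. For fixed $r$, freezing any parts of the collars changes the law on a compact subset of $D$ by a total variation distance that tends to zero. If $q=4$, then for fixed $r'>0$, with probability tending to one, no open path from a free collar and no dual path from a wired collar travels a distance $r'$.
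\end{lemma}
\begin{proof}
We freeze one arc at a time. By duality we may assume that it is free. Let $\mathcal F$ be the event that the chosen part of its collar is closed.

\emph{Case $q<4$.} We use an extremal comparison like the one in \cite[Section~2]{O1}. Take $V^a$ containing the $(r/2,\eps_0)$-collar, with $\eps_0$ so small that this collar misses the compact set. Let $\PP'$ be the free measure on $V^a$. Removing the $(3r/4,\eps_0/2)$-collar from the $(r/2,\eps_0)$-collar leaves a quad with both ends on the arc. Let $\mathcal H$ and $\mathcal H^*$ be the events that an open path, respectively a dual path, joins these ends.

Let $\zeta$ be any configuration outside the $(r/2,\eps_0)$-collar. Conditioning on the crossing farthest from the frozen edges and comparing boundary conditions gives
\[
\PP'[\mathcal F\mid\mathcal H]\le\PP[\mathcal F\mid\zeta]\le\PP'[\mathcal F\mid\mathcal H^*].
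\]
By Bayes' formula, the ratio of the two outer terms is
\begin{equation}\label{eq:cross}
\frac{\PP'[\mathcal H^*\mid\mathcal F]}{\PP'[\mathcal H^*]}\cdot\frac{\PP'[\mathcal H]}{\PP'[\mathcal H\mid\mathcal F]}.
\end{equation}
All four probabilities are bounded below, by \cite[Theorem~1.2]{DMT}. By Lemma~\ref{lem:quad}, $\mathcal H$ and $\mathcal H^*$ are approximated under both measures by connection events in a compact subset of $V$.

The measure $\PP'[\,\cdot\mid\mathcal F]$ lies between $\PP'$ and the free measure on any Jordan domain $V'\Subset V$, once $\eps$ is small. By stability and Lemma~\ref{lem:jordan}, these two bounds have the same limit as $V'\uparrow V$. So \eqref{eq:cross} tends to one. Hence conditioning on $\mathcal F$ changes the law of $\zeta$ by a density that tends to one.

\emph{Case $q=4$.} We may assume that $r'<r/2$ and that the compact set is at distance more than $2r'$ from the boundary. Let $\mathcal A$ be the event that an open path from the collar travels a distance $r'$. Exploring the open cluster of the collar in a monotone coupling shows that it suffices to prove $\PP[\mathcal A]\to0$, for all the partly frozen measures.

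Choose $r_1\ll r$ and then $\eps_1$ small, both fixed. All these measures are dominated by the one in which the $(r_1,\eps_1)$-collars of the wired arcs are open. By Lemma~\ref{lem:tip}, at a cost that is small with $r_1$, we can replace that measure by the free measure on $D^a$, conditioned on the inner sides of these collars being open and wired together. These inner sides form a compact subset of $D$. By mixing, the conditioning multiplies the probability of $\mathcal A$ by at most $C(r_1,\eps_1)$.

Under the free measure, an open path is unlikely to travel a distance $r'$ within a thin layer along the boundary, by RSW for dual paths ending on the free boundary. Otherwise the path meets a fixed compact set. By Theorem~\ref{thm:CLE}, its cluster then reaches the collar with probability tending to zero.
\end{proof}

\begin{proposition}\label{prop:alt}
Suppose that $q=4$, or that all arcs are stable. Wire the wired arcs according to any partition, and fix a disc in $D$. Then the following converge jointly in law: the macroscopic loop segments in a compact subset of $D$, the partition of the wired arcs induced by open paths in $D^a$, and the set of its classes that are joined to the disc. The limit depends only on the marked domain $D$ and on the wiring.
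\end{proposition}
\begin{proof}
Changing the wiring tilts the measure by a bounded function of the induced partition. So we may assume that all wired arcs are wired together.

\emph{Interior observables.} Along each arc, take the tube formed by the inner half of its $(r,\eps)$-collar. Join the tubes of the wired arcs into one annulus inside $D$, which passes between the free tubes and $\partial D$. Let $\mathcal T$ be the event that this annulus contains an open circuit and that each free tube has a lengthwise dual crossing.

Consider the \emph{full-plane} measure conditioned on $\mathcal T$, and reveal the outermost such paths from the outside. What remains is $D^a$ with parts of its collars frozen, modified near the marked points. By Lemmas~\ref{lem:tip} and~\ref{lem:collar}, the law on a compact set is close in total variation to the law in $D^a$. For fixed $r$ and $\eps$, the event $\mathcal T$ is made of connection events and has probability bounded below. So the conditioned law converges as $a\to0$, by Theorem~\ref{thm:CLE}. This proves convergence of interior loop segments and connection events, to a limit that depends only on $D$.

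\emph{Connections to the arcs.} It remains to approximate these by interior connection events. For $q<4$ this is Lemma~\ref{lem:quad}. For $q=4$, we use the last statement of Lemma~\ref{lem:collar} and the screens of Lemma~\ref{lem:tip}. With probability tending to one, a macroscopic open path has three properties. It avoids the free collars. If it reaches a wired collar, it is connected to that arc. If it comes within $r$ of a marked point, it is joined along the screen to the adjacent wired collar. So the partition, and the classes joined to the disc, can be read from the connections between the disc and the wired collars within radius $1-\eps$.
\end{proof}

\subsection{Walls}
Fix $H\ge1$ and a small $\eta>0$. Put
\[
S=[-\eta,\eta]\times[-H+2\eta,H-2\eta],\qquad I=\{0\}\times[-H+3\eta,H-3\eta].
\]
From each point where a loop meets $I$, follow the loop in both directions until it closes or hits $\partial S$. The union of these segments is the \emph{wall}, and their endpoints on $\partial S$ are its \emph{tips}. Between two consecutive tips, the unexplored region enters $S$ in a \emph{bay}. The boundary arc of a bay is entirely free or entirely wired, and the two types alternate. The \emph{shape} $X^a$ of the wall consists of its trace, in the Hausdorff metric, together with the tips, their pairing by the segments, and the types of the bays.

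\begin{lemma}\label{lem:wall}
Under $\PP^a$, the shape $X^a$ converges in law to a shape $X$ with finitely many distinct tips. If $q<4$, every sequence of meshes has a subsequence and a coupling along which, almost surely, $X^a\to X$ and the arcs of all bays are stable.
\end{lemma}
\begin{proof}
A continuous function has only countably many local extreme values. By translation invariance, CLE loops therefore almost surely cross the lines containing $I$ and the sides of $S$ whenever they touch them. They also avoid the corners of $S$ and the ends of $I$. So the segments converge, by Theorem~\ref{thm:CLE}. The tips stay apart by the usual separation argument: with high probability, an open crosscut on one side of a tip and a dual crosscut on the other keep all other segments away from it.

Let $q<4$. Reveal all the loops that meet $I\cup\partial S$. Each macroscopic component $V^a$ of the rest of $S$ that we use below is simply connected and has a free or a wired boundary. It converges in the Carath\'eodory sense to a component $V$ of the corresponding set for CLE. Given the revealed loops, $V$ contains a CLE, by the Markov property in \cite[Section~3.1]{GMQ}.

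Consider a free component, and an increasing event $\mathcal A$ made of connection events in a compact subset of it. Comparison with Jordan subdomains and Lemma~\ref{lem:jordan} give
\[
\liminf_{a\to0}\PP^a_{V}[\mathcal A]\ge\CLE_V[\mathcal A]\qquad\text{almost surely}.
\]
On the other hand, the expectation of $\PP_V^a[\mathcal A]$ is a full-plane probability, which converges to the expectation of the right side. Hence $\PP^a_V[\mathcal A]\to\CLE_V[\mathcal A]$ in probability. Along a subsequence this holds almost surely, for all components and for a countable dense family of events. Wired components are treated by duality.

Now fix a bay and $r>0$. Given the wall, with probability bounded below the bay has a crosscut of its own type that runs close to $\partial S$, from near one tip to near the other. Loops meeting $\partial S$ cannot cross it. So one component $V^a$ contains the part of the bay behind the crosscut, and hence an $(r,\eps_0)$-collar. Sample a sequence of conditionally independent completions of the wall. Almost surely one of them has such a crosscut in the limit, and this gives stability.
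\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}
\begin{proof}
Draw the cylinder with a horizontal circumference, and truncate it at heights $\pm H$ with free boundary. Let $\mu^a$ be the resulting measure. By RSW, dual circuits wrap around the cylinder on both sides of the origin, within height $H$, with probability $1-O(e^{-cH})$. So the truncation changes the probability of $F_{\rm w}^\eps$ by $O(e^{-cH})$. It suffices to prove that $\mu^a[F^\eps_{\rm w}]$ converges for fixed $H$.

Place a first wall at horizontal position $1/2$ and a second one at position $0$. Up to translation, their shapes have the same law $\lambda^a$. By mixing, the law of a wall under $\mu^a$ has a density bounded by $C(\eta)$ with respect to its law under $\PP^a$.

\emph{Step 1: cutting the cylinder.} With probability $1-O(\eta^c)$, the first wall has tips within $\sqrt\eta$ of both the top and the bottom. Join its highest tip to the top, and its lowest tip to the bottom, by polygonal dual paths of length $O(\sqrt\eta)$ that leave $S$ perpendicularly. Close the edges that these paths cross. On the exceptional event, replace the wall by a closed vertical line.

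Given the wall, couple the measures before and after this operation by exploring the open cluster of the closed edges. The second wall and the event $F_{\rm w}^\eps$ are unchanged unless this cluster has diameter at least $1/8$. By RSW, after averaging over the wall, the total error is at most some $\delta(\eta)$ that tends to zero with $\eta$.

\emph{Step 2: the limiting kernel.} After cutting, the unexplored region lifts to a simply connected planar domain. Its marked points are the tips, two of which are doubled, and the exterior of $S$ provides the required sectors. Each arc is polygonal or bounds a bay. The wiring of the wired arcs is determined by the pairing of the tips.

The second wall is an interior observable of this domain. The event $F_{\rm w}^\eps$ is determined by the shape of the first wall and by the connections among the wired arcs and $B_\eps$. By Lemma~\ref{lem:wall} and Proposition~\ref{prop:alt}, the conditional law of the second shape converges to a kernel $\mathcal K(X,\cdot)$. Likewise, the conditional probability of $F^\eps_{\rm w}$ converges to a function $f(X)$. Both depend only on $X$, and not on the subsequence.

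The bounded densities from mixing have weak-$*$ subsequential limits on the coupling space of Lemma~\ref{lem:wall}. So, along a further subsequence, $\lambda^a$ converges to some $\lambda$, and
\begin{equation}\label{eq:fix}
\|\lambda-\lambda\mathcal K\|_{\rm TV}\le\delta(\eta),\qquad
\limsup_{a\to0}\Big|\mu^a[F_{\rm w}^\eps]-\int f\,d\lambda\Big|\le\delta(\eta).
\end{equation}

\emph{Step 3: contraction.} Take any two first walls. Couple the corresponding measures below one auxiliary sample on the strip of half-width $3/8$ around position $0$, wired on its vertical sides. With probability at least $c(H)>0$, independently of $\eta$, this sample has a vertical dual crossing on each side of the second wall. The two configurations can then be made equal between the outermost such crossings. Hence
\[
\|\mathcal K(X,\cdot)-\mathcal K(X',\cdot)\|_{\rm TV}\le1-c(H)
\]
for almost all $X$ and $X'$. By \eqref{eq:fix}, any two subsequential limits satisfy $\|\lambda-\lambda'\|_{\rm TV}\le2\delta(\eta)/c(H)$. Therefore
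\[
\limsup_{a\to0}\mu^a[F^\eps_{\rm w}]-\liminf_{a\to0}\mu^a[F^\eps_{\rm w}]\le2\delta(\eta)+2\delta(\eta)/c(H).
\]
The left side does not depend on $\eta$. Letting $\eta\to0$ completes the proof.
\end{proof}

\end{document}
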